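\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{rmks}{Remarks}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tU}{\widetilde U}
\newcommand{\tG}{\widetilde G}
\newcommand{\hG}{\widehat G}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Bounds on the Lyapunov exponent of the quantum standard map at every irrational period}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the quantized Chirikov map (the kicked rotor) with an analytic kick of arbitrary strength. For every irrational period and every quasi-momentum, the spectral measures have Hausdorff dimension zero and there is no ballistic transport. For every Diophantine period the energy grows at most as a power of $\ln t$, and it stays bounded outside a set of quasi-momenta of dimension zero. These results come from a lower bound on the Lyapunov exponent which is uniform over a large class of stationary unitary operators, including those generated by skew shifts. In higher dimension the method rules out ballistic transport.
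\end{abstract}

\section{Introduction}

\subsection{Quantum standard map}

The quantum standard map, or kicked rotor, is the unitary operator
\[ U = e^{-i\tau (X+\beta)^2/2}\, e^{-iV(\theta)}~, \qquad X = -i\frac{d}{d\theta}~,\]
on $L^2(\R/2\pi\Z)$. The kick $V$ is a real-valued analytic function, $\tau$ is the period, and $\beta\in\R$ is the quasi-momentum. The choice $\tau=\hbar$, $V=\hbar^{-1}\lambda\cos\theta$ quantizes the Chirikov map at coupling $\lambda$. Put $\alpha=\tau/4\pi$ and $e(x)=e^{2\pi i x}$. In the Fourier basis $(\delta_n)_{n\in\Z}$ the momentum $X$ is multiplication by $n$, and
\[ (U\psi)(n) = e\big(-\alpha(n+\beta)^2\big)\sum_m s(n-m)\psi(m)~,\]
where $s(n)$ are the Fourier coefficients of $e^{-iV}$. The quadratic phases are generated by a skew shift. Thus $U$ joins the two examples studied by Shamis and Spencer \cite{SS}.

For large $\lambda$ the classical map is now known to have positive metric entropy \cite{OAI}, of order $\ln\lambda$ \cite{Sl}, and in simulations its momentum diffuses. Casati, Chirikov, Izrailev and Ford \cite{CCIF} discovered numerically that quantization stops the diffusion. Fishman, Grempel and Prange \cite{FGP} explained this as a form of Anderson localization.

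The effect depends on the arithmetic of $\alpha$. For rational $\alpha$ and $\beta=0$ the spectrum is as a rule absolutely continuous, and the energy $\|XU^t\psi\|^2$ grows like $t^2$ \cite{IS,Gu2}. Continuous spectrum also occurs for Liouville $\alpha$ \cite{CG,DF}. The central problem is to prove the suppression of diffusion for strong kicks at a \emph{given} badly approximable period. De Bi\`evre and Forni \cite{DF} single out the case of quadratic irrationals.

Our main result says that at every Diophantine period, whatever the kick and the quasi-momentum, the momentum changes in time $t$ by at most a power of $\ln t$.

Write $X(t)=U^{-t}XU^t$. The trivial bound is $\|X(t)-X\|\le |t|\,\|V'\|_\infty$. A number $\alpha$ is Diophantine if $\|m\alpha\|\ge A^{-1}m^{-A}$ for some $A$ and all $m\ge1$, where $\|\cdot\|$ is the distance to $\Z$. We call $U$ \emph{localized at rate} $c>0$ if there is $C$ such that
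\begin{equation}\label{eq:loc}
|f(U)(n,m)|\le Ce^{C|m|-c|n|}\qquad\text{for all $n,m$ and all Borel $f$ with $|f|\le1$.}
\end{equation}
Then $U$ has an orthonormal basis of exponentially decaying eigenvectors, and $\sup_t\|XU^t\psi\|<\infty$ whenever $\|X\psi\|<\infty$ (see Section~\ref{s:prelim}).

\begin{thm}\label{thm:rotor}
For every analytic kick $V$ there is $c=c(V)>0$ with the following properties.
\begin{enumerate}
\item Let $\alpha$ be irrational and $\beta$ arbitrary. Then the spectral measures of $U$ are carried by a set of Hausdorff dimension zero, and $\|X(t)-X\|=o(t)$.
\item Let $\alpha$ be Diophantine. There is $C=C(V,\alpha)$ such that for every $\beta$ and every $t\ge3$
\[ |U^t(n,m)|\le e^{-c|n-m|}\quad\text{if }|n-m|\ge C\ln^Ct~,\]
and $\|X(t)-X\|\le C\ln^Ct$.
\item For every $\alpha\ne0$, the operator $U$ is localized for all $\beta$ outside a set of Lebesgue measure zero. If $\alpha$ is irrational, the rate is at least $c$. If $\alpha$ is Diophantine, the exceptional set has Hausdorff dimension zero.
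\end{enumerate}
\end{thm}

\begin{rmks}\hfill
\begin{enumerate}
\item The first two parts exclude no kick and no quasi-momentum. They apply, for example, to $V=k\cos\theta$ with any $k$, the golden mean $\alpha$, and $\beta=0$.
\item By the first part, absolutely continuous spectrum and ballistic transport can occur only at rational $\alpha$.
\item For a prescribed value of $\beta$, such as $\beta=0$, we do not prove that the energy is bounded, only that it is at most a power of $\ln t$.
\item The constant $c$ does not depend on the period. It comes from a compactness argument and is not explicit.
\end{enumerate}
\end{rmks}

The difficulty is that a strong kick couples many momenta. One has to bound the \emph{smallest} Lyapunov exponent of a system with many channels, while the Thouless formula and the subharmonicity method of Herman \cite{He} ordinarily control sums of exponents.

We apply Herman's method to a different determinant. As in Kotani theory \cite{Ko,KS}, ballistic motion produces waves which cross the origin without reflection. Such a wave is a retarded solution on the right half-line and an advanced solution on the left one. Both kinds of solution continue analytically to the \emph{same} complex values of the quasi-momentum. At the centre of the resulting disc, the problem of matching them reduces to an invertible Wiener--Hopf operator. This excludes reflectionless waves. A finite-volume criterion, in the spirit of \cite{ASFH}, then gives a positive exponent. Finally, as in \cite{SS}, we use the Thouless formula and a crude bound on the density of states. Here they serve to bring the spectral parameter close to the unit circle.

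For small kicks and most periods, localization was proved by Bourgain \cite{B}. Without a smallness assumption, it is known for related models with $2\times2$ transfer matrices, where the exponent can be computed. These include skew-shift CMV matrices (Kr\"uger \cite{Kr}) and electric quantum walks (Cedzich and Werner \cite{CW}).

The closest work is that of Shi and Wen \cite{SW}. They prove localization for the nearest-neighbour operator $\lambda\Delta+\tan\pi(\theta+n^2\alpha)$, for all $\lambda$ and almost all $(\theta,\alpha)$. Their proof bounds the discrepancy of eigenvalues by traces and Weyl sums, and removes double resonances by transversality. We use both devices in Sections~\ref{s:thouless}--\ref{s:rotor}.

\subsection{General bounds on the Lyapunov exponent}

The positivity of the exponent does not depend on the phases being quadratic. Let $\T=\R/\Z$, let $V$ be a real-valued analytic function on $(\R/2\pi\Z)^d$, and let $S$ be the convolution on $\ell^2(\Z^d)$ with the Fourier coefficients $s(n)$ of $e^{-iV}$. For $\varphi\in\Omega=\T^{\Z^d}$ set
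\[ U=U_\varphi=D_\varphi S~,\qquad (D_\varphi\psi)(n)=e(\varphi(n))\psi(n)~.\]
A probability measure $\PP$ on $\Omega$ is \emph{admissible} if it is stationary and invariant under the maps
\[ \varphi(n)\mapsto\varphi(n)+xn_1+y~,\qquad x,y\in\T~.\]
For $d=1$, the Lyapunov exponent $\gamma(\PP)$ measures the decay of the Green function on the unit circle. It is defined in Section~\ref{s:prelim}.

\begin{thm}\label{th2}
Let $d=1$. There is $\gamma_0=\gamma_0(V)>0$ such that $\gamma(\PP)\ge\gamma_0$ for every admissible $\PP$. Moreover, $U_\varphi$ is localized for $\PP$-almost every $\varphi$. If $\PP$ is ergodic, the rate is at least $\gamma_0/20$.
\end{thm}

\paragraph{Example} Fix $p\ge2$ and $\alpha\in\R$, and let $\PP_{p,\alpha}$ be the law of
\begin{equation}\label{eq:poly}
\varphi_\omega(n)=\alpha n^p+\omega_{p-1}n^{p-1}+\cdots+\omega_1n+\omega_0~,
\end{equation}
with $\omega$ uniform in $\T^p$. Translation of $n$ acts on $\omega$ as a $p$-dimensional skew shift, and $\PP_{p,\alpha}$ is admissible.

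\begin{cor}\label{cor}
Parts 1 and 2 of Theorem~\ref{thm:rotor} hold for the phases \eqref{eq:poly} and every $\omega$, with $C$ depending also on $p$. For irrational $\alpha$, part 3 holds with $\omega_1$ in place of $\beta$, the other coefficients being fixed arbitrarily.
\end{cor}

The first step in the proof of Theorem~\ref{th2} works in every dimension. Let $X$ denote multiplication by $n_1$.

\begin{thm}\label{th3}
For every $d\ge1$ and every admissible $\PP$,
\[ \E\|XU^t\delta_0\|^2=o(t^2)\qquad\text{as }t\to\pm\infty~.\]
\end{thm}

In particular, any finite number of kicked rotors, interacting through an arbitrary analytic kick, have energy $o(t^2)$ after averaging over the quasi-momenta. Localization is not expected for strong kicks when $d\ge3$ (cf.\ \cite{CGS}).

\section{Preliminaries}\label{s:prelim}

Fix $\xi>0$ such that $|s(n)|\le Ce^{-3\xi|n|}$. Unless indicated otherwise, $C$ denotes a constant depending only on $V$ and $\xi$. Everywhere except in Section~\ref{s:herman} we take $d=1$, and $T$ is the shift on $\Omega$.

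For $\Lambda\subset\Z$ let $P_\Lambda$ be the coordinate projection. For $|z|<1$ put
\[ G_\Lambda(z)=(1-zP_\Lambda UP_\Lambda)^{-1}P_\Lambda~,\qquad G=G_\Z~.\]
Replacing $z$ by $e(y)z$ is the same as replacing $\varphi$ by $\varphi+y$. Let $W_a$ be multiplication by $e^{-\xi|n-a+1/2|}$. The part $\Gamma_a$ of $U$ which couples $\{n<a\}$ with $\{n\ge a\}$ has the form
\begin{equation}\label{eq:cut}
\Gamma_a=W_aBW_a~,\qquad\|B\|\le C~.
\end{equation}
This remains true if some entries of $\Gamma_a$ are replaced by zero.

The first lemma is Kolmogorov's inequality.

\begin{lemma}\label{l:kolm}
Let $A$ be a contraction on $\ell^2(\Z)$, let $u,v$ be unit vectors, and let $0<q<1$, $0<r<1$. Then
\[ \int_\T|\langle u,(1-re(y)A)^{-1}v\rangle|^q\,dy\le C_q~,\quad
\int_\T\|W_a(1-re(y)A)^{-1}W_b\|^{1/2}dy\le C~.\]
\end{lemma}

\begin{proof}
The function $f(z)=\langle u,(1-zA)^{-1}u\rangle$ has positive real part and $f(0)=1$. Hence $\cos(\pi q/2)|f|^q\le\Re f^q$, and the right side has mean $1$. Polarization gives the first bound. For the second, bound the square root of the norm by the sum of the square roots of the moduli of the entries.
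\end{proof}

For $a<b$ we measure the transmission through $[a,b)$ by
\[ Y(a,b;z)=\|W_aG_{[a,b)}(z)W_b\|+\|W_bG_{[a,b)}(z)W_a\|+e^{-\xi(b-a)}~.\]

\begin{lemma}\label{l:sub}
For $a<m<b$ and $z=re(y)$, $r<1$,
\[ Y(a,b;z)\le\Phi\, Y(a,m;z)\,Y(m,b;z)~,\]
where $1\le\Phi\le C(1-r)^{-3}$ and $\int_\T\ln\Phi\,dy\le C_1$, with $C_1$ depending only on $V$ and $\xi$.
\end{lemma}

\begin{proof}
Put $G_1=G_{[a,b)}$ and $G_0=G_{[a,m)}+G_{[m,b)}$. By the resolvent identity,
\[ G_1=G_0+zG_0\Gamma_mG_0+z^2G_0\Gamma_mG_1\Gamma_mG_0~.\]
We have $W_a=e^{-\xi(m-a)}W_m$ on $[m,b)$ and $W_b=e^{-\xi(b-m)}W_m$ on $[a,m)$. Therefore $\|W_aG_0W_b\|\le2Y(a,m)Y(m,b)$, and
\begin{equation}\label{eq:half}
\begin{split}
\|W_aG_0W_m\|&\le(1+\|W_mG_0W_m\|)\,Y(a,m)~,\\
\|W_mG_0W_b\|&\le(1+\|W_mG_0W_m\|)\,Y(m,b)~.
\end{split}
\end{equation}
The same bounds hold with the two weights interchanged. By \eqref{eq:cut} we may take $\Phi=C(1+\|W_mG_0W_m\|)^2(1+\|W_mG_1W_m\|)$, and Lemma~\ref{l:kolm} bounds the mean of $\ln\Phi$.
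\end{proof}

The function $Y(0,N;z)$ is also defined at all but finitely many points of the unit circle. It is at least $e^{-\xi N}$, and $\int Y(0,N;re(y))^{1/2}dy\le C$ for $r\le1$. By uniform integrability, $\int\ln Y(0,N;re(y))\,dy$ is continuous in $(\varphi,r)\in\Omega\times[0,1]$. It is non-decreasing in $r$, because $\ln Y$ is subharmonic. Set
\[ F_N(\varphi)=C_1+\int_\T\ln Y(0,N;e(y))\,dy~.\]
Then $F_N$ is continuous, $-\xi N\le F_N\le C$, and $F_{N+N'}\le F_N+F_{N'}\circ T^N$. The \emph{Lyapunov exponent} of a stationary measure $\nu$ is
\begin{equation}\label{eq:gamma}
\gamma(\nu)=-\lim_{N\to\infty}\frac1N\int F_N\,d\nu=\sup_N\Big(-\frac1N\int F_N\,d\nu\Big)\in[0,\xi]~.
\end{equation}
It plays the role of the smallest non-negative exponent of a transfer matrix cocycle, truncated at $\xi$.

We also need a form of Guarneri's bound \cite{Gu1}.

\begin{lemma}\label{l:guar}
Let $\mu$ be the spectral measure of $\delta_n$. Divide the circle into $L$ equal arcs, and let $B$ be a Borel set such that $\mu(B\cap I)\le\eta$ for each of these arcs $I$. Then for $R\ge1$
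\[ \mu(B)\le C(\eta R)^{1/2}+\frac1L\sum_{t=0}^{L-1}\|\one_{|X-n|\ge R}\,U^{-t}\delta_n\|~.\]
\end{lemma}

\begin{proof}
Let $\psi=\one_B(U)\delta_n$. For $f(\zeta)=\sum_{0\le t<L}c_t\zeta^{-t}$, the large sieve inequality gives
\[ \|f(U)\psi\|^2\le\eta\sum_I\max_I|f|^2\le C\eta L\sum|c_t|^2~.\]
By duality, $\sum_{0\le t<L}|\langle\delta_m,U^{-t}\psi\rangle|^2\le C\eta L$ for each $m$. Now average over $t$ the inequality
\[ \mu(B)=\langle U^{-t}\psi,U^{-t}\delta_n\rangle\le\|\one_{|X-n|<R}\,U^{-t}\psi\|+\|\one_{|X-n|\ge R}\,U^{-t}\delta_n\|~.\qedhere\]
\end{proof}

Finally we check the stated consequences of \eqref{eq:loc}. Each orbit $\{U^t\delta_m\}$ is precompact, so the spectrum is pure point. The vectors $\one_{\{\zeta\}}(U)\delta_m$ decay exponentially and span the eigenspaces, and we may orthonormalize them. Let $P_k$ project onto $2^k\le|n|+1<2^{k+1}$. For $k-j$ larger than a constant, \eqref{eq:loc} gives $\|P_kU^tP_j\|\le C4^{-k}$. Hence $2^{k-j}\|P_kU^tP_j\|\le C2^{-|k-j|}$ for all $j,k,t$, with $C$ depending on the constants in \eqref{eq:loc}. By the Schur test, the operators $U^t$ are uniformly bounded on the domain of $X$.

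\section{Application of Herman's method}\label{s:herman}

In this section $d$ is arbitrary and $\PP$ is admissible. Let $\mathfrak M$ be the von Neumann algebra of bounded measurable families $A=(A_\varphi)$ of operators on $\ell^2(\Z^d)$ which are covariant under translations in the directions $2,\dots,d$. By stationarity,
\[ \Tr A=\E\sum_{j\in\Z}A(je_1,je_1)~,\qquad e_1=(1,0,\dots,0)~,\]
is a semifinite trace on $\mathfrak M$. Its $L^1$ and $L^2$ norms are denoted $\|\cdot\|_1$ and $\|\cdot\|_2$. For $d=1$, which is all that Theorems~\ref{thm:rotor} and~\ref{th2} require, $\Tr$ is just the expectation of the usual trace.

We use the following properties of the singular numbers $\mu_t(A)$, $t>0$, which are the same as for matrices \cite{FK}:
\[ \mu_t(1-A)\le1+\mu_t(A)~,\qquad\mu_{2t}(AB)\le\mu_t(A)\mu_t(B)~;\]
multiplication by a contraction does not increase $\mu_t$; and $\Tr g(|A|)=\int_0^\infty g(\mu_t(A))\,dt$ for continuous non-decreasing $g$ with $g(0)=0$.

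The substitutions $\varphi\mapsto\varphi+xn_1+y$ are trace-preserving automorphisms of $\mathfrak M$. In particular, elements of $L^2$ on which $\varphi\mapsto\varphi+y$ acts by different characters are orthogonal.

Let $P^+$ and $P^-$ project onto $\{n_1\ge0\}$ and $\{n_1<0\}$, and let $W=e^{-\xi|X+1/2|}\in L^1$. Define
\begin{align*}
Q&=P^++P^-S~,& S_0&=P^+SP^++P^-S^*P^-~,\\
Z&=P^+D_\varphi+P^-D_\varphi^{-1}~,& R&=P^+SP^-+P^-S^*P^+S~.
\end{align*}
Then $S_0$ is a contraction, and $P^+S+P^-=S_0Q+R$.

The operator $Q$ is invertible. To see this, write $V=V_++V_-$, where $V_+$ contains the Fourier modes with $n_1\ge0$. Then $S=S_+S_-$, where $S_\pm=e^{-iV_\pm}$ and $S_\pm^{-1}$ preserve the range of $P^\pm$. So $P^-SP^-=(P^-S_+P^-)(P^-S_-P^-)$ is invertible on the range of $P^-$, and $Q$ is block triangular with invertible diagonal blocks.

The operators $W^{-2}P^\pm SP^\mp W^{-2}$ and $W^{\pm2}SW^{\mp2}$ are bounded, as are those with $S^*$ in place of $S$. Hence $R$ and the current $J_0=U^*P^+U-P^+=S^*[P^+,S]$ can be written as
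\[ R=WB_1W~,\qquad J_0=WB_0W~,\]
where $B_0=B_0^*$ and $B_1$ are bounded, belong to $L^1$, and do not depend on $\varphi$.

For $r<1$ consider
\[ M=P^+(1-rU)+P^-S(1-rU^*)=(1-rZS_0)Q-rZR~.\]
The equation $M\psi=0$ is the retarded eigenvalue equation on the right and the advanced one on the left. With
\[ \hG=(1-rZS_0)^{-1}~,\qquad K=rWQ^{-1}\hG WZB_1~,\]
we obtain
\begin{equation}\label{eq:match}
(1-K)W=WQ^{-1}\hG M~.
\end{equation}

The next proposition shows that $1-K$ has few small singular numbers, uniformly in $r$. It is an analogue of the log-H\"older estimate of Craig and Simon \cite{CS}. We first deduce the theorem from it.

\begin{prop}\label{p:herman}
For all $r<1$ and $0<\kappa\le1/2$,
\[ \Tr\one_{[0,\kappa]}(|1-K|)\le\frac{C}{\ln(1/\kappa)}~.\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th3}]
Let $\mathfrak A\subset\mathfrak M$ consist of the families covariant under all translations. It carries the finite trace $\cT(A)=\E A(0,0)$. The operator $J=U^*XU-X\in\mathfrak A$ is the convolution with symbol $-\partial_1V$, so $\cT(J)=0$.

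The operators $v_t=(X(t)-X)/t$ are the forward (for $t>0$) and backward (for $t<0$) averages of $U^{-j}JU^j$. By the mean ergodic theorem in $L^2(\mathfrak A,\cT)$, they have the \emph{same} limit $v$ as $t\to+\infty$ and as $t\to-\infty$. The limit is bounded and self-adjoint, commutes with $U$, and is unchanged by $\varphi\mapsto\varphi+y$. Also $\cT(AJ)=\cT(Av)$ for every $A\in\mathfrak A$ commuting with $U$.

Since $\cT(v_t^2)=t^{-2}\E\|XU^t\delta_0\|^2$, we must show that $v=0$. As $\cT(v)=0$, it is enough to show that $v\le0$. Suppose instead that $\Pi=\one_{[\epsilon,\infty)}(v)\ne0$ for some $\epsilon>0$. For $1/2\le r<1$ let $G=(1-rU)^{-1}$ and
\[ \Psi=\sum_{t\in\Z}r^{|t|}U^t\,\Pi=(1-r^2)GG^*\Pi~,\qquad A=W\Psi W\ge0~.\]
We show that $A$ provides a large approximate kernel of $1-K$.

\vspace{1mm}\noindent{\bf i)} \emph{The states in the range of $\Pi$ pass from left to right:}
\begin{equation}\label{eq:pass}
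\|P^-U^t\Pi W\|_2+\|P^+U^{-t}\Pi W\|_2\to0\qquad(t\to+\infty)~.
\end{equation}
Every sequence of times with $|t|\to\infty$ has a subsequence along which, almost surely, $v_t\to v$ strongly. Then $X(t)/t=v_t+X/t$ converges to $v$ on finitely supported vectors, and hence in the strong resolvent sense. Let $0\le g\le1$ be continuous, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\epsilon,\infty)$. Along the subsequence, $\|g(X(t)/t)\Pi\delta_n\|\to0$ for every $n$. This norm dominates $\|P^-U^t\Pi\delta_n\|$ when $t>0$, and $\|P^+U^t\Pi\delta_n\|$ when $t<0$. Dominated convergence gives \eqref{eq:pass}.

\vspace{1mm}\noindent{\bf ii)} \emph{$\|(1-K)A\|_1\to0$ as $r\to1$.} We have $M\Psi=(1-r^2)(P^+G^*+P^-SG)\Pi$. Expand in powers of $r$. By orthogonality of characters and \eqref{eq:pass},
\[\begin{split}
\|M\Psi W\|_2^2&=(1-r^2)^2\sum_{t\ge0}r^{2t}\Big(\|P^+U^{-t}\Pi W\|_2^2+\|P^-U^{t+1}\Pi W\|_2^2\Big)\\
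&=o(1-r^2)~.
\end{split}\]
The operator $(ZS_0)^t$ involves only the characters $e(\pm ty)$, so in the same way $\|WQ^{-1}\hG\|_2^2\le C(1-r^2)^{-1}$. The claim follows from \eqref{eq:match} and the Cauchy--Schwarz inequality.

\vspace{1mm}\noindent{\bf iii)} \emph{There are $\eta,c_1>0$, independent of $r$, such that $E=\one_{[\eta,\infty)}(A)$ satisfies $\Tr E\ge c_1$.} The translates of $J_0$ in the first direction add up to $J$. By stationarity,
\[ \Tr(AB_0)=\Tr(\Psi J_0)=\cT(\Psi J)=\cT(\Psi v)\ge\epsilon\,\cT(\Psi)=\epsilon\,\cT(\Pi)~.\]
The last equality holds because $\cT(U^t\Pi)=0$ for $t\ne0$, by invariance under $\varphi\mapsto\varphi+y$. Next, $rUG=G-1$ gives
\[ r^2G^*J_0G=(1-r^2)G^*P^+G-G^*P^+-P^+G+P^+~,\]
so $(1-r^2)\|G^*J_0G\|\le C$. Therefore $\|\Psi^{1/2}J_0\Psi^{1/2}\|\le C$. By the polar decomposition of $\Psi^{1/2}W$, also $\|A^{1/2}B_0A^{1/2}\|\le C$. Hence
\[\begin{split}
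\epsilon\,\cT(\Pi)&\le\Tr\big(EA^{1/2}B_0A^{1/2}E\big)+\Tr\big((1-E)AB_0\big)\\
&\le C\Tr E+\eta\|B_0\|_1~,
\end{split}\]
and a small $\eta$ will do.

\vspace{1mm}
Now let $E'=\one_{[0,\kappa]}(|1-K|)$. Then
\[ \|(1-E')E\|_1\le\kappa^{-1}\|(1-K)E\|_1\le(\kappa\eta)^{-1}\|(1-K)A\|_1\to0\qquad(r\to1)~.\]
Thus $c_1\le\Tr E\le\Tr E'+o(1)$. For small $\kappa$ this contradicts Proposition~\ref{p:herman}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:herman}]
For $|w|\le1$ put $Z(w)=Z\,w^{|2X+1|}$, and define $\hG(w)$ and $K(w)$ with $Z(w)$ in place of $Z$. For $w=e(u)$, this is exactly the effect of the substitution
\[ \varphi\mapsto\varphi+(2n_1+1)u\]
on \emph{both} half-spaces, because $Z$ contains $D_\varphi$ on the right and $D_\varphi^{-1}$ on the left. Hence the traces considered below are constant on the circle $|w|=1$. At the centre, $\hG(0)=1$ and $K(0)=0$.

The contractions $Z(w)$ are holomorphic in the open disc and strongly continuous in the closed disc. Let
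\[ L=\big((WQ^{-1})^*WQ^{-1}+W^2\big)^{1/2}\in L^2~,\qquad H(w)=L\hG(w)L~.\]
Then $K(w)$ and $H(w)$ are bounded, holomorphic in $L^1$ for $|w|<1$, and continuous in $L^1$ for $|w|\le1$.

For a holomorphic family $a(w)$ with $a-1\in L^1$, differentiation gives
\begin{equation}\label{eq:lap}
\partial\bar\partial\Tr\ln\frac{a^*a+\kappa^2}{1+\kappa^2}
=\kappa^2\Tr\big[(a^*a+\kappa^2)^{-1}a'^*(aa^*+\kappa^2)^{-1}a'\big]\ge0
\end{equation}
(cf.\ \cite{Br}). If $a$ is invertible one may take $\kappa=0$, and the trace is then harmonic.

First take $a=1+H$. Since $\Re\hG\ge0$, we have $\Re H\ge0$. Thus $a$ is invertible and $a^*a\ge1+H^*H$. By the mean value property, at $w=1$,
\[ \Tr\ln(1+H^*H)\le\Tr\ln(a^*a)=2\Tr\ln(1+L^2)\le C~.\]
There are contractions $A_1,A_2\in\mathfrak M$ with $WQ^{-1}=A_1L$ and $W=LA_2$. Hence $\mu_{2t}(K)\le\mu_t(H)\mu_t(B_1)$. Using $(1+xy)^2\le(1+x^2)(1+y^2)$, we get
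\begin{equation}\label{eq:upper}
\Tr\ln^+|1-K|\le\Tr\ln(1+|K|)\le\Tr\ln(1+H^*H)+\|B_1\|_2^2\le C~.
\end{equation}

Now take $a=1-K$, and let $f(x)=\ln\frac{x^2+\kappa^2}{1+\kappa^2}$. By \eqref{eq:lap}, the function $\Tr f(|1-K(w)|)$ is subharmonic. It vanishes at $w=0$, so it is non-negative at $w=1$. Since $f\le2\ln^+$ everywhere and $f\le\ln\kappa$ on $[0,\kappa]$,
\[ 0\le2\Tr\ln^+|1-K|-\ln(1/\kappa)\Tr\one_{[0,\kappa]}(|1-K|)~.\]
Together with \eqref{eq:upper}, this is the assertion.
\end{proof}

\section{Application of the Thouless formula}\label{s:thouless}

We return to $d=1$. For an interval $\Lambda=[a,b)$ of length $N$, let
\[ \tU_\Lambda(n,m)=e(\varphi(n))\sum_{j\in\Z}s(n-m+jN)~,\qquad n,m\in\Lambda~.\]
This periodic restriction is unitary on $\ell^2(\Lambda)$. Put $\tG_\Lambda(z)=(1-z\tU_\Lambda)^{-1}$ and $W_\Lambda=W_a+W_b$. By the decay of $s$, each of the operators
\begin{equation}\label{eq:bdry}
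\tU_\Lambda P_\Lambda-P_\Lambda UP_\Lambda\qquad\text{and}\qquad\Gamma_\Lambda=P_\Lambda U-\tU_\Lambda P_\Lambda
\end{equation}
has the form $W_\Lambda BW_\Lambda$ with $\|B\|\le C$.

Let $\rho_\Lambda$ be the normalized eigenvalue counting measure of $\tU_\Lambda$. Its discrepancy is $\cD_\Lambda=\sup_I|\rho_\Lambda(I)-|I||$, where $I$ runs over arcs and $|I|$ is normalized length. Call $n\in\Lambda$ \emph{central} if $n-a\ge N/4$ and $b-n\ge N/4$. Denote by $g_n(z)$ the $n$-th row of $\tG_\Lambda(z)W_\Lambda$.

Throughout this section $\nu$ is a stationary measure, invariant under $\varphi\mapsto\varphi+y$, with $\gamma=\gamma(\nu)>0$. A family of pairs $(\varphi,\Lambda)$ is called \emph{$\nu$-distributed} if
\[ \frac1{|\Lambda'|}\sum_{n\in\Lambda'}h(T^n\varphi)\to\int h\,d\nu\qquad\text{as }|\Lambda|\to\infty\]
for every continuous $h$, uniformly over the family and over the subintervals $\Lambda'\subset\Lambda$ with $|\Lambda'|\ge|\Lambda|/4$.

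\begin{lemma}\label{l:off}
Fix $0<r<1$ and a $\nu$-distributed family. If $N=|\Lambda|$ is large enough and $n$ is central, then $\|g_n(z)\|\le e^{-0.22\gamma N}$ for $|z|=r$ and for $|z|=1/r$.
\end{lemma}

The threshold for $N$ depends on $r$, but the rate does not.

\begin{proof}
Let $h(\varphi)=\ln Y(0,\ell;r)+\ln(C(1-r)^{-3})$, with $C$ from Lemma~\ref{l:sub}. By the invariance of $\nu$ and monotonicity in $r$, we have $\int h\,d\nu\le\int F_\ell\,d\nu+C_r$. Fix $\ell$ so large that this is less than $-0.95\gamma\ell$.

Split an interval $[a',b')$ into blocks of length $\ell$ and at most two shorter pieces. Apply Lemma~\ref{l:sub} and average over the $\ell$ positions of the blocks. This gives
\[ \ln Y(a',b';re(y))\le\frac1\ell\sum_{a'\le j<b'}h(T^j\varphi+y)+C_{\ell,r}~.\]
The functions $h(\cdot+y)$ form a compact subset of $C(\Omega)$ and have the same integral. Therefore, for large $N$ and all $|z|=r$,
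\[ Y(a,n;z)+Y(n,b;z)\le2e^{-0.9\gamma N/4}~.\]

On $|z|=r$ all resolvents have norm at most $(1-r)^{-1}$. Let $G_0=G_{[a,n)}+G_{[n,b)}$. We use the resolvent identity twice, first with \eqref{eq:bdry} and then with \eqref{eq:cut}, and finally \eqref{eq:half}:
\[\begin{split}
\|W_n\tG_\Lambda W_\Lambda\|&\le C_r\|W_nG_\Lambda W_\Lambda\|\le C_r'\|W_nG_0W_\Lambda\|\\
&\le C_r''\big(Y(a,n;z)+Y(n,b;z)\big)~.
\end{split}\]
The same bound holds for $\|W_\Lambda\tG_\Lambda W_n\|$. This settles $|z|=r$. For $|z|=1/r$ use $\tG_\Lambda(z)=1-\tG_\Lambda(1/\bar z)^*$. The identity term contributes at most $Ce^{-\xi N/4}$, and $\xi\ge\gamma$.
\end{proof}

\begin{prop}\label{p:thouless}
Fix $\sigma>0$ and a $\nu$-distributed family. Let $N=|\Lambda|$ be large enough, let $n$ be central, and assume that $\cD_\Lambda\le N^{-2\sigma}$. Then
\[ \|g_n(z)\|\le e^{-\gamma N/5}\qquad\text{whenever }|z|\le1\text{ and }\|\tG_\Lambda(z)\|\le e^{N^\sigma}~.\]
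\end{prop}

\begin{proof}
Let $\Delta(z)=\det(1-z\tU_\Lambda)$. The finite-volume Thouless formula reads
\[ \ln|\Delta(z)|=N\int\ln|1-z\zeta|\,d\rho_\Lambda(\zeta)~.\]
By Koksma's inequality \cite{KN}, the integral of a function $f$ against $\rho_\Lambda$ differs from its Lebesgue mean by at most $\cD_\Lambda\operatorname{Var}f$.

Take $r=e^{-\gamma/100}$. On $|z|=1/r$ we get $\ln|\Delta|\le\gamma N/100+o(N)$. The vector $\Delta g_n$ is a polynomial in $z$. By Lemma~\ref{l:off} and the maximum principle,
\[ |\Delta(z)|\,\|g_n(z)\|\le e^{-0.21\gamma N+o(N)}\qquad(|z|\le1/r)~.\]

Now let $z$ be as in the statement, and put $f(\zeta)=\max(\ln|1-z\zeta|,-N^\sigma)$. This function equals $\ln|1-z\zeta|$ on the spectrum of $\tU_\Lambda$. Its Lebesgue mean is non-negative, and its variation is at most $2(N^\sigma+\ln2)$. Hence $\ln|\Delta(z)|\ge-CN^{1-\sigma}$, and the claim follows.
\end{proof}

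For localization we use, with $N=2^k$, the intervals
\[ \Lambda_N^0=[-N,N)~,\qquad\Lambda_N^+=[2N,10N)~,\qquad\Lambda_N^-=[-10N,-2N)~.\]

\begin{prop}\label{p:loc}
Suppose that $\varphi$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] The family of pairs $(\varphi,\Lambda_N^0)$, $(\varphi,\Lambda_N^\pm)$ is $\nu$-distributed.
\item[(b)] For some $\sigma>0$ and all large $k$, each of the three intervals has $\cD_\Lambda\le|\Lambda|^{-2\sigma}$.
\item[(c)] For every $\sigma>0$ and all large $k$, the spectrum of $\tU_{\Lambda_N^0}$ is at distance at least $2e^{-N^\sigma}$ from the spectra of $\tU_{\Lambda_N^\pm}$.
\end{enumerate}
Then $U_\varphi$ is localized at rate $\gamma/20$.
\end{prop}

\begin{proof}
Take $\sigma$ from (b) and $k$ large. Let $\Lambda$ be one of the three intervals, and let $A_\Lambda$ be the set of points of the circle at distance at least $e^{-N^\sigma}$ from the spectrum of $\tU_\Lambda$. We claim that for central $n$
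\begin{equation}\label{eq:mass}
\|\one_{A_\Lambda}(U)\delta_n\|\le Ce^{-\gamma|\Lambda|/5}~.
\end{equation}

Let $\mu$ be the spectral measure of $\delta_n$. Let $\psi_l(\zeta)$ be the density of the measure $A\mapsto\langle\delta_l,\one_A(U)\delta_n\rangle$ with respect to $\mu$. Then $\psi_n=1$ and $\int|\psi_l|^2d\mu\le1$. For $\mu$-almost every $\zeta$ the sequence $\psi=(\psi_l(\zeta))_l$ solves $U\psi=\zeta\psi$, so
\[ (\zeta-\tU_\Lambda)P_\Lambda\psi=\Gamma_\Lambda\psi~.\]
For $\zeta\in A_\Lambda$, Proposition~\ref{p:thouless} with $z=\bar\zeta$ gives $1=|\psi_n|\le Ce^{-\gamma|\Lambda|/5}\|W_\Lambda\psi\|$. Squaring and integrating over $A_\Lambda$ proves \eqref{eq:mass}.

By (c), the sets $A_{\Lambda_N^0}$ and $A_{\Lambda_N^\pm}$ cover the circle, for either sign. Splitting $f$ accordingly, we obtain for $|f|\le1$, $|m|\le N/2$ and $4N\le|n|\le8N$
\[ |f(U)(n,m)|\le Ce^{-2\gamma N/5}\le Ce^{-\gamma|n|/20}~.\]
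This covers all pairs with $|n|$ large and $|n|\ge16|m|$. For the other pairs \eqref{eq:loc} is trivial.
\end{proof}

\section{Theorem~\ref{th2}: proof}

Two more lemmas are needed. We state them, prove the theorem, and then return to their proofs.

\begin{lemma}\label{l:sing}
If $U_\varphi$ has purely singular spectrum, then $F_N(\varphi)\to-\infty$.
\end{lemma}

\begin{lemma}\label{l:x}
Fix any $\varphi$, and let $\varphi^x(n)=\varphi(n)+xn$. Then $\varphi^x$ satisfies condition (b) of Proposition~\ref{p:loc} for almost every $x$. It satisfies condition (c) for all $x$ outside a set of Hausdorff dimension zero.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th2}]
We first show that the spectrum is almost surely singular. By Theorem~\ref{th3} and Fatou's lemma, almost surely
\[ \liminf_{L\to\infty}L^{-2}\sum_{0\le t<L}\|XU^{-t}\delta_0\|=0~.\]
For such $\varphi$, let $B$ be a set on which the spectral measure $\mu$ of $\delta_0$ is at most $A$ times normalized Lebesgue measure. Lemma~\ref{l:guar} with $\eta=A/L$ and $R=\epsilon L$ gives $\mu(B)\le C(A\epsilon)^{1/2}$ for every $\epsilon>0$. So $\mu$ is singular. By stationarity the same holds for all $\delta_n$.

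By Lemma~\ref{l:sing}, $F_N\to-\infty$ almost surely. Since $F_N\le C$, we have $\E F_N<0$ for some $N$, and \eqref{eq:gamma} gives $\gamma(\PP)>0$. The admissible measures form a weakly compact set. By \eqref{eq:gamma}, $\gamma$ is a supremum of continuous functions on this set. It therefore attains its minimum $\gamma_0$, which is positive.

For localization, use the ergodic decomposition of $\PP$. Almost every $\varphi$ is generic, in both directions, for its ergodic component $\nu_\varphi$. Hence condition (a) holds with $\nu=\nu_\varphi$. Almost every component is carried by $\{F_N\to-\infty\}$, so $\gamma(\nu_\varphi)>0$.

We must also check that $\nu_\varphi$ is invariant under the addition of constants. Let $h(\varphi)=e(\sum_jk_j\varphi(j))$ be a character of $\Omega$ with $k=\sum k_j\ne0$. The substitution $\varphi\mapsto\varphi^x$ multiplies $h(T^n\varphi)\overline{h(\varphi)}$ by $e(knx)$. So the functions $h\circ T^n$ are orthogonal in $L^2(\PP)$, and $\int h\,d\nu_\varphi=0$ almost surely. This is the required invariance.

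Conditions (b) and (c) hold almost surely by Lemma~\ref{l:x}, Fubini's theorem and the invariance of $\PP$. Proposition~\ref{p:loc} now applies. If $\PP$ is ergodic, then $\nu_\varphi=\PP$ and the rate is at least $\gamma_0/20$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sing}]
Write $z=re(y)$. We claim that for fixed $n$
\begin{equation}\label{eq:tozero}
\sup_{r<1}\int_\T\big(|G(z)(n,m)|^{1/2}+|G(z)(m,n)|^{1/2}\big)dy\to0\qquad(|m|\to\infty)~.
\end{equation}
Given $\epsilon>0$, choose a compact set $F$ of zero length such that $u=\one_F(U)\delta_n$ satisfies $\|u-\delta_n\|<\epsilon$. By Lemma~\ref{l:kolm}, replacing $\delta_n$ by $u$ changes the integral by at most $C\epsilon^{1/2}$.

Let $O\subset\T$ be an open set of measure less than $\epsilon$ containing $\{y:e(-y)\in F\}$. By H\"older's inequality and Lemma~\ref{l:kolm} with $q=3/4$, the integral over $O$ is at most $C\epsilon^{1/3}$. The vectors $G(z)u$ and $G(z)^*u$ with $r<1$, $y\notin O$ form a precompact set, so their $m$-th coordinates tend to zero uniformly. This proves \eqref{eq:tozero}.

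Summing over the entries, with Lemma~\ref{l:kolm} providing domination, we find that
\[ \Theta_N=\|W_0GW_N\|+\|W_NGW_0\|\qquad\text{satisfies}\qquad\sup_{r<1}\int_\T\Theta_N^{1/2}dy\to0~.\]
Let $G'$ be the resolvent of the contraction obtained from $U$ by removing the couplings across $0$. Let $G''$ be the resolvent after also removing those across $N$. Then $G_{[0,N)}$ is a diagonal block of $G''$. Two applications of the resolvent identity and \eqref{eq:cut} give
\[ Y(0,N;z)\le e^{-\xi N}+C\big(1+\|W_0G'W_0\|\big)\big(1+\|W_NG''W_N\|\big)\Theta_N~.\]
By H\"older's inequality and Lemma~\ref{l:kolm}, $\sup_{r<1}\int Y(0,N;z)^{1/6}dy\to0$. Jensen's inequality completes the proof.
\end{proof}

Before proving Lemma~\ref{l:x} we record two estimates, which are also used in the next section. Put $f_t(\varphi)=U_\varphi^t(0,0)$ for $t\ge1$. The operator $\Gamma_\Lambda$ has trace norm at most $C$, so telescoping gives
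\[ \tr\tU_\Lambda^t=\sum_{n\in\Lambda}f_t(T^n\varphi)+O(t)~.\]
By the Erd\H{o}s--Tur\'an inequality \cite{KN}, for $N=|\Lambda|$ and any $\ell\ge1$,
\begin{equation}\label{eq:ET}
\cD_\Lambda\le\frac C\ell+\frac{C\ell}N+C\sum_{1\le t\le\ell}\frac1t\Big|\frac1N\sum_{n\in\Lambda}f_t(T^n\varphi)\Big|~.
\end{equation}
Next, $\|e^{\xi|X|}U^j\delta_0\|\le C^j$ and unitarity imply $\|X^iU^j\delta_0\|\le C_ij^i$ for $j\ge1$. If $\varphi'(n)-\varphi(n)=\sum_{i<p}\omega_in^i$ with $\omega\in\R^p$, telescoping gives
\begin{equation}\label{eq:lip}
|f_t(\varphi')-f_t(\varphi)|\le2\pi\sum_{j=1}^t\Big\|\sum_{i<p}\omega_iX^i\,U_\varphi^j\delta_0\Big\|\le C_p\,t^p|\omega|~.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:x}]
We have $f_t(T^n\varphi^x)=e(tnx)h_n(x)$, where $h_n(x)=f_t((T^n\varphi)^x)$. The function $h_n$ is periodic and bounded by $1$, and by \eqref{eq:lip} it has Lipschitz constant $Ct^2$. Integration by parts gives
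\[ \Big|\int_\T e(t(n-m)x)\,h_n\overline{h_m}\,dx\Big|\le\frac{Ct}{|n-m|}\qquad(n\ne m)~.\]
Hence $\int|\sum_{n\in\Lambda}f_t(T^n\varphi^x)|^2dx\le Ct|\Lambda|\ln|\Lambda|$. Taking $\ell=|\Lambda|^{1/3}$ in \eqref{eq:ET}, we get $\int\cD_\Lambda\,dx\le C|\Lambda|^{-1/4}$. By Markov's inequality and the Borel--Cantelli lemma, (b) holds with $\sigma=1/16$ for almost every $x$.

For (c), note that replacing $\varphi$ by $\varphi^x$ replaces $\tU_\Lambda$ by $e(xX)\tU_\Lambda$. The eigenvalues of this analytic unitary family can be written as $e(\vartheta_j(x))$ with $\vartheta_j$ real-analytic. The derivative $\vartheta_j'$ is the expectation of $X$ in an eigenvector, so it lies in the convex hull of $\Lambda$.

Thus the difference between a branch for $\Lambda_N^0$ and a branch for $\Lambda_N^\pm$ has derivative between $N$ and $11N$ in absolute value. There are $O(N^2)$ pairs of branches. For fixed $\sigma$, the set of $x\in[0,1]$ for which the separation fails at scale $N$ is therefore covered by $CN^3$ intervals of length $e^{-N^\sigma}$. The limit superior of these sets has Hausdorff dimension zero. It remains to take the union over $\sigma=1,\frac12,\frac13,\dots$
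\end{proof}

\section{Quantum standard map: proofs}\label{s:rotor}

The phases of the rotor are $-\alpha n^2-2\alpha\beta n-\alpha\beta^2$. They have the form \eqref{eq:poly} with $p=2$, leading coefficient $-\alpha$, and $\omega_1=-2\alpha\beta$. The constant term only multiplies $U$ by a scalar. For rational $\alpha\ne0$, part 3 of Theorem~\ref{thm:rotor} follows from Theorem~\ref{th2} applied to $\PP_{2,-\alpha}$. The rest of Theorem~\ref{thm:rotor} is the case $p=2$ of Corollary~\ref{cor}.

So let $\alpha$ be irrational and $\varphi=\varphi_\omega$. Constants may now depend on $p$ and $\alpha$, but not on $\omega$. Call $N$ \emph{$\kappa$-good} if
\[ \|m\alpha\|\ge N^{-1/2}\qquad\text{for }1\le m\le N^\kappa~.\]
If $q>2$ is a continued fraction denominator of $\alpha$, then $\|m\alpha\|\ge1/(2q)$ for $1\le m<q$. So $4q^2$ is $\frac14$-good, and every irrational $\alpha$ has infinitely many good scales. If $\alpha$ is Diophantine, then for some $\kappa>0$ all large $N$ are $\kappa$-good.

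\begin{lemma}\label{l:weyl}
The family of all pairs $(\varphi_\omega,\Lambda)$ is $\PP_{p,\alpha}$-distributed. For every $\kappa>0$ there is $\sigma\in(0,1)$ such that $\cD_\Lambda\le N^{-2\sigma}$ for all $\omega$, whenever $N=|\Lambda|$ is large and $\kappa$-good.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rotor} and Corollary~\ref{cor} using Lemma~\ref{l:weyl}]
By Theorem~\ref{th2}, $\gamma=\gamma(\PP_{p,\alpha})\ge\gamma_0$. We take $c=\gamma_0/20$.

Given $n$ and $N$, let $\Lambda$ be an interval of length $N$ centred at $n$. From \eqref{eq:bdry},
\[ P_\Lambda G(z)=\tG_\Lambda(z)P_\Lambda+z\tG_\Lambda(z)\Gamma_\Lambda G(z)~.\]
The operator $U^t$ is the $t$-th Taylor coefficient of $G$. Take the $n$-th row, restrict it to the complement of $\Lambda$, and apply Cauchy's formula. For $t\ge0$ and $0<r<1$ we obtain
\begin{equation}\label{eq:cauchy}
\|\one_{|X-n|\ge N}\,U^{-t}\delta_n\|\le\frac{Cr^{-t}}{1-r}\max_{|z|=r}\|g_n(z)\|~.
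\end{equation}

For fixed $r$, Lemma~\ref{l:off} and \eqref{eq:cauchy} with $N=|n-m|$ give
\begin{equation}\label{eq:soft}
|U^t(n,m)|\le C_r\,r^{-t}e^{-\gamma|n-m|/5}\qquad\text{for all }n,m\text{ and }t\ge0~.
\end{equation}
If $N$ is large and good, we may instead take $r=1-e^{-N^\sigma}$. Then $\|\tG_\Lambda(z)\|\le e^{N^\sigma}$ on $|z|=r$, so Proposition~\ref{p:thouless} and \eqref{eq:cauchy} give
\begin{equation}\label{eq:hard}
\|\one_{|X-n|\ge N}\,U^{-t}\delta_n\|\le e^{-\gamma N/6}\qquad\text{for }0\le t\le e^{N^\sigma}~.
\end{equation}

To pass from entries to the momentum, let $A$ be the part of $U^t$ with $|n-m|\le R$. The function $x\mapsto e^{ixX}Ae^{-ixX}$ is a trigonometric polynomial of degree at most $R$, so Bernstein's inequality gives $\|[X,A]\|\le R\|A\|$. Estimating the other diagonals one at a time, we get
\begin{equation}\label{eq:bern}
\|X(t)-X\|=\|[X,U^t]\|\le R+2\sum_{|j|>R}|j|\sup_n|U^t(n,n+j)|~.
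\end{equation}

\vspace{1mm}\noindent{\bf Part 1.} Given $\epsilon>0$, use \eqref{eq:bern} with $R=\epsilon t$ and \eqref{eq:soft} with $r=e^{-\gamma\epsilon/10}$. The sum tends to zero as $t\to\infty$. Hence $\|X(t)-X\|=o(t)$.

Let $\mu$ be the spectral measure of $\delta_n$, and let $N$ be large and $\frac14$-good. Divide the circle into $L=\lfloor e^{N^\sigma}\rfloor$ equal arcs, and let $B_N$ be the union of those of $\mu$-measure at most $N^{-4}$. By Lemma~\ref{l:guar} and \eqref{eq:hard}, $\mu(B_N)\le CN^{-3/2}$. So $\mu$-almost every point lies outside $B_N$ for all large good $N$. The complement of $B_N$ consists of at most $N^4$ arcs of length $2\pi/L$. Therefore $\mu$ is carried by a set of Hausdorff dimension zero. Take the union of these sets over $n$.

\vspace{1mm}\noindent{\bf Part 2.} All large $N$ are good. By \eqref{eq:hard} with $N=|n-m|$,
\[ |U^t(n,m)|\le e^{-\gamma|n-m|/6}\qquad\text{if }|n-m|\ge R=C\ln^{1/\sigma}t~.\]
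Now \eqref{eq:bern} gives $\|X(t)-X\|\le R+C$.

\vspace{1mm}\noindent{\bf Part 3.} We check the conditions of Proposition~\ref{p:loc}. Condition (a) holds for every $\omega$ by Lemma~\ref{l:weyl}. By Lemma~\ref{l:x}, condition (b) holds for almost every $\omega_1$, and condition (c) holds outside a set of $\omega_1$ of dimension zero. For Diophantine $\alpha$, Lemma~\ref{l:weyl} gives (b) for every $\omega_1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:weyl}]
We use Weyl's inequality in the following form \cite[Section~4]{GT}. Let $P$ be a real polynomial of degree $j\ge1$ with leading coefficient $a$, and suppose that $|N^{-1}\sum_{n\in\Lambda}e(P(n))|\ge\eta$, where $0<\eta<1/2$. Then $\|ma\|\le C\eta^{-C}N^{-j}$ for some $1\le m\le C\eta^{-C}$, with $C$ depending only on $j$.

We have $T^n\varphi_\omega=\varphi_{\omega(n)}$, where $\omega_i(n)$ is a polynomial in $n$ of degree $p-i$ with leading coefficient $\binom pi\alpha$. For $k\in\Z^p\setminus\{0\}$, the leading coefficient of $k\cdot\omega(n)$ is therefore $m'\alpha$ with an integer $m'$, $1\le|m'|\le C|k|$. Since $\alpha$ is irrational, Weyl's inequality gives
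\[ \frac1N\sum_{n\in\Lambda}e(k\cdot\omega(n))\to0\qquad(N\to\infty)~,\]
uniformly in $\omega$ and in the position of $\Lambda$. This is the first assertion.

If $N$ is large and $\kappa$-good, the same inequality bounds these averages by $N^{-\epsilon}$ for all $0<|k|\le N^\epsilon$, where $\epsilon=\epsilon(\kappa,p)>0$. The function $\omega\mapsto f_t(\varphi_\omega)$ is bounded by $1$. It has mean zero, because it is multiplied by $e(ty)$ when $y$ is added to $\omega_0$. By \eqref{eq:lip} its Lipschitz constant is at most $Ct^p$. Approximating it by its Fej\'er mean of degree $N^{\epsilon/2p}$, we obtain
\[ \Big|\frac1N\sum_{n\in\Lambda}f_t(T^n\varphi_\omega)\Big|\le Ct^pN^{-\epsilon/4p}+CN^{-\epsilon/2}~.\]
Inserting this in \eqref{eq:ET}, with $\ell$ a sufficiently small power of $N$, gives the bound on $\cD_\Lambda$.
\end{proof}

\end{document}
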